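\documentclass[leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{example}{Example}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathcal A}
\def\T{\mathcal T}
\def\ML{\mathcal{ML}}
\def\PML{\mathcal{PML}}
\def\up{{\uparrow}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{The Poset of Laminations and the Closure of a Bers Slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Alvarez and Geoghegan, extending a theorem of McCord, compare a topological poset with its order complex by studying pre-images of up-sets. We carry their method over to the poset of geodesic laminations, and apply it to the question of whether the closure of Teichm\"uller space in the Bers embedding is a closed ball. In the sense of shape theory it is: {\it the closure has trivial shape, and its boundary is joined to Thurston's sphere by a pair of cell-like maps}. Topologically it is not: {\it in complex dimension at least two, the closure of a Bers slice is never locally connected}. We also prove Bromberg's conjecture that $AH(M)$ fails to be locally connected for every compact hyperbolizable $3$-manifold $M$ with a boundary component of genus at least two.
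\end{abstract}

\maketitle

\section{Introduction}

\subsection{An Overview}
Bers \cite{Be} realized the Teichm\"uller space of a surface as a bounded domain in a complex vector space. The domain is an open cell, and it is an old question whether its closure is a closed cell. Minsky \cite{Mi} proved that it is in complex dimension one. In this paper we answer the question in all higher dimensions.

Teichm\"uller space has another compactification, due to Thurston, which certainly is a closed cell. A point of Thurston's boundary determines a geodesic lamination, its support. A point of the Bers boundary also determines one, its end-invariant. Laminations are partially ordered by inclusion, so the two boundaries lie over a single poset.

This suggests the method of Alvarez and Geoghegan \cite{AG}. Following McCord \cite{McC}, they prove that the map from the order complex of a topological poset to the poset is a weak homotopy equivalence by showing that pre-images of basic up-sets are contractible. Contractibility comes from a projection of the order relation whose fibers have trivial shape. Our poset is not polyhedral, so their theorem does not apply, but its proof can be imitated, with Thurston's sphere in the role of the order complex. The result is our Comparison Theorem, which determines the shape of the Bers compactification.

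Our second theorem says that this is as close as the two compactifications come. Along the pre-image of the up-set of a single curve, the Bers compactification can fail to be locally connected, and in dimension at least two such a failure always occurs. The two proofs are independent of one another. Earlier work is discussed in Section \ref{place}.

\subsection{Deformation Spaces}
All manifolds are orientable. A compact $3$-manifold $M$ is {\it hyperbolizable} if its interior has a complete hyperbolic metric. We write $AH(M)$ for the space of conjugacy classes of discrete faithful representations $\pi_1(M)\to PSL_2(\C)$, with the algebraic topology.

Let $S$ be a surface of genus $g$ with $p$ punctures. Its Teichm\"uller space $\T(S)$ has complex dimension $\xi(S)\coloneqq 3g-3+p$, which we assume is positive. For $Y\in\T(S)$ the {\it Bers slice} $B_Y$ is the set of quasi-Fuchsian representations of $\pi_1(S)$ whose bottom conformal boundary is $Y$. Its closure $\overline B_Y$ is compact, and is homeomorphic to the closure of the Bers embedding based at $Y$.

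\begin{Def} A {\it compact deformation space} $Z$ is one of the following:
\begin{itemize}
\item the closure of a Bers slice $B_Y$;
\item the closure of a component of the interior of $AH(M)$, where $M$ is hyperbolizable, has incompressible boundary and is acylindrical. In this case $S$ denotes the union of the non-toral components of $\partial M$, assumed non-empty.
\end{itemize}
We write $\partial Z$ for the set of points added in taking the closure.
\end{Def}

\begin{Def} A Bers slice, or a component of the interior of $AH(M)$, {\it self-bumps} at a point of its closure if it meets every sufficiently small neighborhood of that point in a disconnected set.
\end{Def}

\subsection{The Poset and the Comparison Space}
Let $\ML(S)$ be the space of compactly supported measured laminations, and let $\PML(S)$ be Thurston's sphere of projective classes. The support of $\lambda$ is $|\lambda|$. We write $\mathcal L$ for the set of all supports, including the empty one, partially ordered by inclusion.

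\begin{notation} For $\mu\in\mathcal L$ we write $\up\mu\coloneqq\{\nu\in\mathcal L\mid\mu\leq\nu\}$. Each component of $\mu$ which is not a closed curve fills a subsurface with geodesic boundary. Adding all these boundary curves to $\mu$ gives $\hat\mu\in\mathcal L$. Now cut $S$ along the closed leaves of $\hat\mu$. The union of the pieces which contain no leaf of $\mu$, regarded as a punctured surface, is $S_\mu$.
\end{notation}

Each $\rho\in Z$ has an {\it end-invariant} $E(\rho)\in\mathcal L$, the union of its accidental parabolic curves and its ending laminations. It is non-empty exactly when $\rho\in\partial Z$.

\begin{Def} The {\it Comparison Space} is the pullback of the order relation,
$$\Delta\coloneqq\{(\rho,[\lambda])\in\partial Z\times\PML(S)\mid\ |\lambda|\leq E(\rho)\}.$$
The {\it Comparison Maps} are its projections to $\partial Z$ and to $\PML(S)$.
\end{Def}

\begin{example} When $S$ is a once-punctured torus, distinct non-empty laminations are incomparable and both Comparison Maps are homeomorphisms. This is Minsky's theorem. When $S$ is a five-punctured sphere neither map is injective. A pair of disjoint curves accounts for a segment in $\PML(S)$ but only one point of $\partial Z$. A single curve is one point of $\PML(S)$ but is parabolic on a whole disk in $\partial Z$.
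\end{example}

\subsection{Main Theorems}
A non-empty compact subset of a Euclidean space has {\it trivial shape} if it is null-homotopic in each of its neighborhoods. A map of compact spaces is {\it cell-like} if all its fibers have trivial shape.

\begin{thm}\label{main}{\bf (Comparison Theorem)} Let $Z$ be a compact deformation space.
\begin{enumerate}[\rm (i)]
\item For every $\mu\in\mathcal L$ the set $E^{-1}(\up\mu)$ has trivial shape. In particular $Z$ has trivial shape.
\item Both Comparison Maps are cell-like. Hence $\partial Z$ has the shape, and so the \v Cech cohomology, of the sphere $\PML(S)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{wild}{\bf (Failure of Local Connectivity)}
\begin{enumerate}[\rm (i)]
\item If $\xi(S)\geq2$ then, for every $Y\in\T(S)$, the slice $B_Y$ self-bumps and $\overline B_Y$ is not locally connected.
\item If $M$ is compact and hyperbolizable, with a boundary component of genus at least two, then every component of the interior of $AH(M)$ self-bumps and $AH(M)$ is not locally connected.
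\end{enumerate}
\end{thm}

In (ii) the boundary may be compressible. For example, $M$ may be a handlebody.

\begin{cor} When $\xi(S)\geq2$, $\overline B_Y$ is not a continuous image of a closed ball, and the Bers boundary is not a continuous image of a sphere.
\end{cor}
\begin{proof} Hausdorff images of balls and spheres are locally connected. If the frontier of a bounded open subset of Euclidean space is locally connected, then so is its closure.
\end{proof}

\subsection{Known theorem on cell-like maps}
In \cite{AG} cell-like maps run between polyhedra, and are homotopy equivalences. By Theorem \ref{wild} our spaces are not polyhedra, and we use instead a theorem of Sher \cite{Sh}.

\begin{thm}\label{sher} If there is a cell-like map between two finite-dimensional compact metrizable spaces, then they have the same shape.
\end{thm}

\section{The place of the two theorems}\label{place}

\subsection{Global results}
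The Ending Lamination Theorem \cite{BCM} lists the points of $Z$, but it does not give the topology. Kerckhoff and Thurston \cite{KT} showed that the natural map between two Bers slices need not extend to their closures. Brock \cite{Br2} showed that $E$ is discontinuous for the quotient topology coming from $\PML(S)$, and that it is semicontinuous with respect to inclusion. That semicontinuity is what makes $\Delta$ compact. Ohshika \cite{Oh2} studied the non-Hausdorff quotient of the Bers boundary by the fibers of $E$. We know of no earlier determination of the shape or the cohomology of the Bers boundary when $\xi(S)\geq 2$.

\subsection{Local results}
Anderson and Canary \cite{AC} discovered that a limit of hyperbolic structures can wrap around a cusp. McMullen \cite{McM} used wrapping to show that quasi-Fuchsian space self-bumps, and Bromberg and Holt \cite{BH} did the same for manifolds containing a primitive essential annulus. Bromberg \cite{Bm} then proved that the space of all Kleinian punctured torus groups is not locally connected, and Magid \cite{Ma} extended this to closed surface groups.

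Bromberg conjectured that the failure is general, and that it occurs in Bers slices too; see \cite{Bm} and the survey \cite{Ca}. The known proofs rely on wrapping, which does not happen in a Bers slice or for an acylindrical manifold. For those spaces the results known to us go the other way: there is local connectivity, and no self-bumping, at points with no new parabolics and at quasiconformally rigid points \cite{BBCM}, \cite{BBCLM}.

\subsection{What we borrow}
From Bromberg we take the idea of looking for a bounded component in a plane of cusp shapes, and of copying it infinitely often by Dehn filling. Proposition \ref{criterion} is a simple form of that idea. Iterated Dehn twisting goes back to \cite{KT} and \cite{BO}. The new ingredient is the source of the bounded component: it is cut off by two segments of elliptic representations which cross.

\section{Preliminaries}

\subsection{Tools for the Comparison Theorem}
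Let $Z$ be a compact deformation space. Its compactness is due to Bers \cite{Be} and Thurston \cite{Th}. It lies in a character variety, so it is metrizable and finite-dimensional.

\begin{thm}\label{elt} Every end-invariant $\mu$ satisfies $\mu=\hat\mu$. For each $\mu\in\mathcal L$ with $\mu=\hat\mu$, the conformal boundary defines a bijection $E^{-1}(\mu)\to\T(S_\mu)$ whose inverse is continuous.
\end{thm}
\begin{proof} The invariants are defined by \cite{Bo}, are realized in $Z$ by \cite{Oh1}, and are complete by \cite{BCM}. The inverse is continuous because quasiconformal deformations depend continuously on their Beltrami coefficients.
\end{proof}

\begin{thm}\label{length} Translation length extends to a continuous function $(\rho,\lambda)\mapsto\ell_\rho(\lambda)$ on $Z\times\ML(S)$, homogeneous in $\lambda$. It vanishes exactly when $|\lambda|\leq E(\rho)$. If $\rho$ has end-invariant $\mu$ and conformal boundary $X\in\T(S_\mu)$, then $\ell_\rho\leq2\ell_X$ on $\ML(S_\mu)$.
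\end{thm}
\begin{proof} Continuity is the main theorem of \cite{Br1}, where $\ell_\rho(\lambda)$ is identified with the length of the realizable part of $\lambda$. The unrealizable minimal laminations are the components of $E(\rho)$; see \cite{Bo}, \cite{Br2}. The inequality is that of Bers \cite{Be}.
\end{proof}

\subsection{Tools for Theorem \ref{wild}}
We use three further theorems on Kleinian groups.

\begin{thm}\label{closed}{\rm(\cite{J})} A limit of discrete faithful representations of a non-abelian free group of finite rank is discrete and faithful.
\end{thm}

\begin{thm}\label{susskind}{\rm(\cite{SS})} Let $H$ and $H'$ be geometrically finite subgroups of a torsion-free Kleinian group which contains no copy of $\mathbb Z^2$. Then their limit sets satisfy $\Lambda(H)\cap\Lambda(H')=\Lambda(H\cap H')$.
\end{thm}

Let $N$ be a geometrically finite hyperbolic $3$-manifold. Select some of its rank two cusps, and a basis $(x,m_x)$ for each selected cusp group. The {\it $k$-filling} of such a cusp is the Dehn filling which imposes the relation $m_x=x^k$. When $x$ acts as $z\mapsto z+1$, the element $m_x$ acts as $z\mapsto z+w_x$ with $w_x\notin\R$.

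\begin{thm}\label{filling} Perform a $k_x$-filling on each selected cusp. If all $|k_x|$ are large, the result has a geometrically finite structure with the same conformal boundary as $N$, whose cusps are the unfilled cusps of $N$. As $\min|k_x|\to\infty$ the induced representations of $\pi_1(N)$, suitably conjugated, converge to the holonomy of $N$. The complex lengths of $x$ and $m_x$ are $L$ and $wL$, where
\begin{equation}\label{dehn}
(k_x-w)L=\pm2\pi i\qquad\text{and}\qquad w\to w_x.
\end{equation}
\end{thm}
\begin{proof} This is the hyperbolic Dehn filling theorem in infinite volume \cite{BO}, \cite{Co}. For the form in which the conformal boundary is held fixed see \cite{Bm}, \cite{Ma}, \cite{FPS}. Equation (\ref{dehn}) says that the new meridian turns once about the core geodesic.
\end{proof}

\section{Pre-images of up-sets}

In this section we prove Theorem \ref{main}. We begin with a convenient parametrization of Teichm\"uller space.

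\begin{lemma}\label{param} For every $\mu\in\mathcal L$ there is a homeomorphism $X\colon\ML(S_\mu)\to\T(S_\mu)$ such that $\ell_{X(\lambda)}(\lambda)$ is a bounded function of $\lambda$.
\end{lemma}
\begin{proof} Both spaces are products over the components of $S_\mu$, and lengths add, so we may assume $S_\mu$ is connected. Fix $X_0\in\T(S_\mu)$, and let $r^2$ be the extremal length of $\lambda$ on $X_0$. Let $X(\lambda)$ be the point at distance $r$ along the Teichm\"uller ray from $X_0$ which contracts $\lambda$. This is a homeomorphism, by Teichm\"uller's theorem and \cite{HM}. The extremal length of $\lambda$ on $X(\lambda)$ is $r^2e^{-2r}\leq1$. The square of hyperbolic length is at most extremal length times hyperbolic area.
\end{proof}

\begin{prop}\label{upsets} For every $\mu\in\mathcal L$ the set $F_\mu\coloneqq E^{-1}(\up\mu)$ has trivial shape.
\end{prop}
\begin{proof} By Theorem \ref{length}, $F_\mu$ is compact. By Theorem \ref{elt}, $F_\mu=F_{\hat\mu}$, so we assume $\mu=\hat\mu$. We induct on the dimension of $\T(S_\mu)$. If it is zero then $\mu$ is maximal in $\mathcal L$, and $F_\mu$ is a point by Theorem \ref{elt}.

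Otherwise let $D$ be the closed ball obtained by adding $\PML(S_\mu)$ to $\ML(S_\mu)$ at infinity. For $\lambda\in\ML(S_\mu)$ let $\rho_\lambda\in E^{-1}(\mu)$ be the representation with conformal boundary $X(\lambda)$. Define $Q\subseteq F_\mu\times D$ by
$$Q\coloneqq\{(\rho_\lambda,\lambda)\mid\lambda\in\ML(S_\mu)\}\ \cup\ \{(\rho,[\lambda])\in F_\mu\times\partial D\mid\ell_\rho(\lambda)=0\}.$$

We check that $Q$ is closed. The second set is closed, and the first is the graph of a continuous function on the interior of $D$. So suppose $\rho_{\lambda_j}\to\rho$ and $\lambda_j\to[\lambda]\in\partial D$. Then $\lambda_j/s_j\to\lambda$ for some $s_j\to\infty$. The numbers $\ell_{\rho_{\lambda_j}}(\lambda_j)$ are bounded, by Theorem \ref{length} and Lemma \ref{param}. Dividing by $s_j$ gives $\ell_\rho(\lambda)=0$, as required.

Consider the projection $Q\to D$. Its fiber over an interior point is a point. Its fiber over $[\lambda]\in\partial D$ is $F_{\mu\cup|\lambda|}$, which has trivial shape by induction. So this projection is cell-like.

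Next consider $Q\to F_\mu$. If $E(\rho)=\mu$, the fiber over $\rho$ is a point, by Theorems \ref{elt} and \ref{length}. If not, $E(\rho)-\mu$ is a non-empty lamination in $S_\mu$, and the fiber is the simplex of projective measures supported in it. So this projection is cell-like too.

By Theorem \ref{sher}, $F_\mu$ has the shape of $D$.
\end{proof}

Taking $\mu$ empty shows that $Z$ has trivial shape. The space $\Delta$ is compact by Theorem \ref{length}. Its fiber over $[\lambda]$ is $F_{|\lambda|}$, and its fiber over $\rho$ is the simplex of projective measures supported in $E(\rho)$. Thus both Comparison Maps are cell-like, and Theorem \ref{main} is proved.

\section{The special case of the twice-punctured torus}\label{torus}

The whole argument for Theorem \ref{wild} can be seen in a Bers slice of the twice-punctured torus $\Sigma$. We treat that case here, and record the necessary changes in the next two sections.

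\vskip 5pt
{\bf Strategy.} A representation in which a curve $c$ is parabolic lies in a complex line of representations, obtained by shearing along $c$. We find such a line in which the discrete faithful locus has a bounded piece. Dehn filling then places infinitely many separate copies of that piece near one point of $\overline B_Y$.

\subsection{Shearing}
Choose disjoint curves $c$ and $e$ which cut $\Sigma$ into two once-punctured annuli, and a curve $a$ crossing each of them once. The group $G=\pi_1(\Sigma)$ is free on $a,c,e$. Writing $c'=aca^{-1}$, we may take the punctures to be represented by $c^{-1}e$ and $e^{-1}c'$. Let $b=eac^{-1}$. This is the curve obtained by pushing $a$ across a puncture, so it is simple and disjoint from $a$. Put
$$H_0\coloneqq\langle c,e,c'\rangle,\qquad H_1\coloneqq a^{-1}H_0a.$$
These are the groups of $\Sigma-c$ on the two sides of $c$, and $H_0\cap H_1=\langle c\rangle$. The group $H_0$ is generated by the two pants groups $P=\langle c,e\rangle$ and $P'=\langle e,c'\rangle$.

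\begin{notation} We write $U_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$, $u=\left(\begin{smallmatrix}1\\0\end{smallmatrix}\right)$, and $[v,v']=\det(v,v')$ for $v,v'\in\C^2$.
\end{notation}

\begin{Def} A representation $\theta\colon G\to PSL_2(\C)$ is {\it normalized} if it is discrete and faithful, takes peripheral elements to parabolics, and has $\theta(c)=U_1$. For $t\in\C$ its {\it shear} $\theta_t$ agrees with $\theta$ on $H_0$ and has $\theta_t(a)=\theta(a)U_t$. We write
$$\A(\theta)\coloneqq\{t\in\C\mid\theta_t\text{ is discrete and faithful}\}.$$
\end{Def}

Note that $\theta_t(H_1)=U_{-t}\theta(H_1)U_t$. For an integer $n$ we have $\theta_n=\theta\circ\tau^n$, where the automorphism $\tau$ is a Dehn twist about $c$.

\begin{lemma}\label{affine} To each normalized $\theta$ are associated non-constant affine functions $h_a,h_b\colon\C\to\C$, defined up to sign and continuous in $\theta$, with the following properties. Here $x\in\{a,b\}$.
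\begin{enumerate}[\rm (i)]
\item If $h_x(t)\in(-2,2)$ then $t\notin\A(\theta)$.
\item If $\theta(x)$ is parabolic then $h_x(0)=\pm2$. For nearby normalized representations $h_x(0)=\pm2\cosh(L/q)$, where $L$ is the small complex length of $x$ and $q$ is a fixed positive integer.
\item If $\theta(e)$ is parabolic, the ratio of the slopes of $h_a$ and $h_b$ is not real.
\item If $\theta(H_0)$ and $\theta(H_1)$ are quasi-Fuchsian, the zeros of $h_a$ and $h_b$ are joined by a path in $\C-\A(\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof} Lift $\theta$ to $SL_2(\C)$. For both $a$ and $b$ we have $\theta_t(x)=\theta(x)U_t$. Define
$$h_x(t)\coloneqq\tr\theta_t(x)=\tr\theta(x)+t\,[u,\theta(x)u].$$
The slope is non-zero, since otherwise $\theta(x)$ and $\theta(c)$ would generate a solvable group. Parts (i) and (ii) are clear, with $q=2$.

For (iii), put $v=\theta(a)u$, an eigenvector of $\theta(c')$. Up to sign the ratio of slopes is $[u,\theta(e)v]/[u,v]$. Change coordinates so that $\theta(e)$ is translation by $2$, and let $z$ and $z'$ be the fixed points of $\theta(c)$ and $\theta(c')$ in the new coordinate. The ratio becomes
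\begin{equation}\label{ratio}
\pm\frac{z-z'-s}{z-z'},\qquad\text{with } s=2.
\end{equation}
Now $\theta(P)$ and $\theta(P')$ are thrice-punctured sphere groups. So they are Fuchsian lattices, and their limit circles are the horizontal lines through $z$ and $z'$. If (\ref{ratio}) were real these lines would coincide. Then $\theta(H_0)$ would be a Fuchsian group containing a lattice with infinite index, which is impossible.

For (iv), return to the original coordinate and let $\Lambda_i=\Lambda(\theta(H_i))-\{\infty\}$. This is a Jordan curve with a point removed. Hence the set of differences
$$W\coloneqq\{z_1-z_0\mid z_0\in\Lambda_0,\ z_1\in\Lambda_1\}$$
is path connected. If $t\in W$, the limit sets of $\theta_t(H_0)$ and $\theta_t(H_1)$ share a point other than $\infty$. Since $H_0\cap H_1=\langle c\rangle$, Theorem \ref{susskind} shows that $t\notin\A(\theta)$. Finally, the zero of $h_x$ is $\theta(x)^{-1}(\infty)-\theta(x)(\infty)$. It lies in $W$ because $x^{-1}cx\in H_1$ and $xcx^{-1}\in H_0$.
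\end{proof}

\subsection{Two segments which cross}
By Lemma \ref{affine}(i) each of $a$ and $b$ provides a straight segment which misses $\A(\theta)$. When $a$ and $b$ are both parabolic these segments have a common endpoint at $0$. We show that a small perturbation makes them cross, and that we can choose on which sides of them $0$ lies.

\begin{prop}\label{island} Let $\theta^*$ be normalized. Assume that $\theta^*(a)$ and $\theta^*(b)$ are parabolic, that $\theta^*(H_0)$ and $\theta^*(H_1)$ are quasi-Fuchsian, and that the ratio of the slopes of $h_a^*$ and $h_b^*$ is not real. Let $w_a,w_b\in\C-\R$. Suppose that for each pair of signs $(\epsilon_a,\epsilon_b)$ we are given normalized representations $\theta^k\to\theta^*$ in which the complex length $L_{x,k}$ of $x\in\{a,b\}$ satisfies
$$(\epsilon_xk-w_{x,k})L_{x,k}=\pm2\pi i,\qquad w_{x,k}\to w_x.$$
Then, for some pair of signs and all large $k$, there is a closed curve in $\C-\A(\theta^k)$ with non-zero winding number about $0$.
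\end{prop}
\begin{proof} Choose the signs of the functions so that $h^*_x(0)=2$ and $h^k_x\to h^*_x$. Denote their zeros by $t^*_x$ and $t^k_x$. Lemma \ref{affine}(iv) gives a path $\gamma$ from $t^*_a$ to $t^*_b$ which misses $\A(\theta^*)$. By Theorem \ref{closed}, some compact neighborhood $K$ of $\gamma$ misses $\A(\theta^*)$, and misses $\A(\theta^k)$ for large $k$. Since $0\in\A(\theta^*)$, there is a round disk $D$ about $0$ disjoint from $K$.

Let $J^*$ be the closed curve made of $[0,t_a^*]$, $\gamma$ and $[t_b^*,0]$. The two segments lie in the lines $\im h^*_a=0$ and $\im h^*_b=0$, which are transverse. So $J^*$ cuts $D$ into two sectors, and its winding numbers about them differ by one. Choose $y\in D$, on neither line, about which $J^*$ has non-zero winding number.

By Lemma \ref{affine}(ii), with $C=4\pi^2/q^2$,
\begin{equation}\label{expand}
h^k_x(0)=2-\frac{C}{k^2}-\frac{2C\epsilon_xw_x}{k^3}+o(k^{-3}).
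\end{equation}
Since $w_x\notin\R$, we can choose $\epsilon_a$ and $\epsilon_b$ so that, for both $x$ and all large $k$, the number $\im h^k_x(0)$ has the same sign as $\im h^*_x(y)$.

Let $p_k$ be the point where the lines $\im h^k_a=0$ and $\im h^k_b=0$ meet. By (\ref{expand}) both lines pass within $O(k^{-3})$ of $0$, and their angle is bounded away from zero. Therefore $p_k=O(k^{-3})$, and for large $k$ the real number
$$h^k_x(p_k)=2-Ck^{-2}+O(k^{-3})$$
lies in $(0,2)$. By Lemma \ref{affine}(i), the segments $[p_k,t^k_a]$ and $[p_k,t^k_b]$ miss $\A(\theta^k)$. Join their far ends to the ends of $\gamma$ by short segments in $K$. We get closed curves $J^k\subseteq\C-\A(\theta^k)$ converging uniformly to $J^*$. For large $k$ they have non-zero winding number about $y$.

By our choice of signs, neither $\im h^k_a$ nor $\im h^k_b$ vanishes on the segment $[0,y]$. That segment also misses $K$, so it misses $J^k$. Hence $J^k$ has non-zero winding number about $0$.
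\end{proof}

\subsection{A criterion for failure of local connectivity}
We state this step in the generality needed later.

\begin{prop}\label{criterion} Let $\Pi$ be a finitely generated group containing $G$, and let $\mathcal Z$ be any space of conjugacy classes of discrete faithful representations of $\Pi$. Let $\rho_n\to\sigma$ in $\mathcal Z$, where $\sigma|G$ is normalized. Suppose the complex length $L_n$ of $\rho_n(c)$ satisfies
$$(n-w_n)L_n=\pm2\pi i,\qquad w_n\to w\notin\R,$$
and that some closed curve $J\subseteq\C-\A(\sigma|G)$ has non-zero winding number about $w$. Then $\mathcal Z$ is not locally connected at $\sigma$. Moreover, any subset of $\mathcal Z$ containing all the $\rho_n$ meets every small neighborhood of $\sigma$ in a disconnected set.
\end{prop}
\begin{proof} For $\rho$ near $\sigma$ write $\rho(c)=\exp X$, where $X$ is near $X_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and has eigenvalues $\pm L/2$. Since $\rho(c)$ is not elliptic, either $L=0$ or $L\notin i\R$. In the first case put $\omega(\rho)=\infty$. In the second put $\omega(\rho)=\pm2\pi i/L$, choosing the sign so that $\im\omega(\rho)$ and $\im w$ have opposite signs. Then $\omega$ is a continuous map from a neighborhood of $\sigma$ in $\mathcal Z$ to the Riemann sphere, and $\omega(\rho_n)=n-w_n$ for large $n$. When $\omega(\rho)$ is finite, $\exp(\omega(\rho)X)$ is trivial in $PSL_2(\C)$, so
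\begin{equation}\label{power}
\rho(c)^n=\exp\big((n-\omega(\rho))X\big).
\end{equation}

We claim that $\sigma$ has a neighborhood $V$ such that $n-\omega(\rho)\notin J$ for all $\rho\in V$ and all integers $n$. If not, there are $\sigma_j\to\sigma$ in $\mathcal Z$ and integers $n_j$ with $n_j-\omega(\sigma_j)\to t\in J$. By (\ref{power}), $\sigma_j(c)^{n_j}\to U_t$. So the discrete faithful representations $(\sigma_j|G)\circ\tau^{n_j}$ converge to $(\sigma|G)_t$. Theorem \ref{closed} gives $t\in\A(\sigma|G)$, a contradiction.

Let $\Omega$ be the component of $\C-J$ containing $w$. It is bounded. By the claim,
$$V_n\coloneqq\{\rho\in V\mid n-\omega(\rho)\in\Omega\}$$
is open and closed in $V$. It does not contain $\sigma$. For large $n$ it contains $\rho_n$, but it does not contain $\rho_{n'}$ when $n'$ is much larger than $n$. Thus no connected subset of $V$ is a neighborhood of $\sigma$, and the last assertion follows as well.
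\end{proof}

\subsection{Three Dehn fillings}\label{three}
Let $M=\Sigma\times[0,3]$, and let $N$ be the complement of the link
$$\big((c\cup e)\times\{1\}\big)\ \cup\ \big((a\cup b)\times\{2\}\big).$$
By Section \ref{appendix}, $N$ has a geometrically finite structure whose only cusps come from the link and the punctures. After a quasiconformal deformation its bottom conformal boundary is $Y$. For each component $x$ of the link we use the basis consisting of its level longitude and a meridian $m_x$.

A $k$-filling of $x$ changes the manifold only by a twist along the vertical annulus above $x$. So it gives back $M$, by a homeomorphism which is the identity below $x$ and a power of the Dehn twist about $x$ above. Throughout, $G$ denotes the fundamental group of the surface at level $3/2$. This surface is $\pi_1$-injective in $M$, so at each stage the holonomy restricts to a representation of $G$ which is normalized after conjugation.

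\vskip 5pt
{\it First filling.} In $N$ the curve $e$ is parabolic, so by Lemma \ref{affine}(iii) the ratio of slopes is not real. Fill $e$, with a coefficient so large that this remains true. Call the result $N^*$, and let $\theta^*$ be its representation of $G$. From now on we use the new product structure, in which $N^*$ is the complement of $c\times\{1\}$ and $(a\cup b)\times\{2\}$. The marked surface $Y$ at the bottom has not changed.

The groups $\theta^*(H_i)$ are finitely generated subgroups of a geometrically finite group of infinite covolume, so they are geometrically finite \cite{Mo}. A parabolic element of $\theta^*(H_i)$ is homotopic in $M$ into a puncture, or to a power of $a$, $b$ or $c$. Since $a$ and $b$ cross $c$, such an element is peripheral in $H_i$. Hence $\theta^*(H_i)$ is quasi-Fuchsian.

\vskip 5pt
{\it Second filling.} Fill $a$ and $b$ with coefficients $\epsilon_ak$ and $\epsilon_bk$. By Theorem \ref{filling} the hypotheses of Proposition \ref{island} hold. Fix signs and a value of $k$ for which its conclusion holds. Call the manifold $N'$ and its representation $\theta$. Then $N'$ is the complement of $c\times\{1\}$ in $M$.

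Let $\sigma$ be the restriction of the holonomy of $N'$ to the copy of $M$ below level $1$. When a loop is pushed from level $3/2$ down to level $1/2$, it acquires a meridian at each crossing with $c$. Thus, for the appropriate orientation of $m_c$, we have $\theta=(\sigma|G)_w$, where $U_w$ is the holonomy of $m_c$. It follows that $\A(\sigma|G)=\A(\theta)+w$. So some closed curve in $\C-\A(\sigma|G)$ has non-zero winding number about $w$.

\vskip 5pt
{\it Third filling.} Fill $c$ with coefficient $n$, and mark the result by the copy of $M$ below level $1$. By Theorem \ref{filling} we get representations $\rho_n\in B_Y$ which converge to $\sigma$ and satisfy the hypotheses of Proposition \ref{criterion}. This proves Theorem \ref{wild}(i) for the twice-punctured torus.

\section{The special case of the five-punctured sphere}\label{sphere}

Now let $\Sigma$ be the five-punctured sphere, with $G=\langle p_1,\dots,p_5\mid p_1p_2p_3p_4p_5\rangle$. We use the four simple curves
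$$a=p_2p_3,\qquad b=p_5p_1,\qquad c=p_1p_2,\qquad e=p_3p_5.$$
Again $a$ is disjoint from $b$, $c$ is disjoint from $e$, and both $a$ and $b$ cross $c$. Put $H_0=\langle p_3,p_4,p_5\rangle$ and $H_1=\langle p_1,p_2\rangle$. Since $ce$ is conjugate to $p_4^{-1}$, the pants groups generating $H_0$ are $P=\langle c,e\rangle$ and $P'=\langle p_3,p_5\rangle$. The shear $\theta_t$ is defined to be $\theta$ on $H_0$ and $U_{-t}\theta U_t$ on $H_1$. Only Lemma \ref{affine} needs a new proof.

\begin{proof}[Proof of Lemma \ref{affine} for the five-punctured sphere]
Each parabolic $\theta(p_j)$ has a lift of the form $y\mapsto y+[v_j,y]v_j$, where $v_j\in\C^2$ is unique up to sign. The product of two such matrices, with vectors $v$ and $v'$, has trace $2-[v,v']^2$. Define
$$h_a(t)\coloneqq[U_{-t}v_2,v_3],\qquad h_b(t)\coloneqq[U_{-t}v_1,v_5].$$
The slopes are $-[u,v_2][u,v_3]$ and $-[u,v_1][u,v_5]$. They are non-zero because no $p_j$ commutes with $c$.

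We have $\tr\theta_t(x)=2-h_x(t)^2$. If $h_x(t)$ is non-zero and lies in $(-2,2)$ then $\theta_t(x)$ is elliptic. If it is zero then two of the $\theta_t(p_j)$ commute. This gives (i), and also (ii) with $q=4$.

For (iii) recall the normal form of a thrice-punctured sphere group. If $A$, $B$ and $AB$ are parabolic, and $A$ and $B$ do not commute, then after conjugation
$$AB=U_2,\qquad A=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad B=U_{-1}AU_1$$
in $PSL_2(\C)$. Applied to $p_1,p_2$, this shows that $[u,v_1]=\pm[u,v_2]$. So the ratio of slopes is $\pm[u,v_5]/[u,v_3]$. Applied to $p_3,p_5$, it shows that this ratio has the form (\ref{ratio}) with $s=-1$, where $z'$ is now the fixed point of $\theta(p_3)$. It is not real, for the same reason as before.

For (iv), the zero of $h_a$ is the fixed point of $\theta(p_2)$ minus that of $\theta(p_3)$. The zero of $h_b$ is the fixed point of $\theta(p_1)$ minus that of $\theta(p_5)$. Both lie in the set $W$, which as before is path connected and misses $\A(\theta)$.
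\end{proof}

The rest of Section \ref{torus} applies without change.

\section{The General Case}\label{general}

\subsection{Choice of a subsurface}
For Theorem \ref{wild}(i), let $M=S\times[0,3]$ and identify $S$ with the top boundary. For Theorem \ref{wild}(ii), let $S$ be a component of $\partial M$ of genus at least two, with a collar $S\times[0,3]$ in which $S$ is level $3$.

If $S$ has positive genus it contains an essential two-holed torus $\Sigma$. Otherwise it contains an essential five-holed sphere $\Sigma$. A hole may be a puncture. Let $\delta$ be the multicurve with one component for each isotopy class of non-peripheral boundary curves of $\Sigma$. We require:
\begin{itemize}
\item[$(*)$] Every essential disk or annulus in $M$, whose boundary lies in the union of $S$ and the tori of $\partial M$, crosses $\delta$.
\end{itemize}

In case (i) there are no such disks or annuli. In case (ii) we use the doubly incompressible measured laminations on $\partial M$. Each of these has positive intersection with the boundary of every essential disk and annulus, and they form a non-empty open set \cite{Le}. The orbit of $[\delta]$ under the mapping class group is dense in $\PML(S)$. So, after moving $\Sigma$ by a mapping class of $S$, some doubly incompressible lamination has support $\delta$ on $S$. This gives $(*)$.

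By the Loop Theorem and the Annulus Theorem, $(*)$ has three consequences. The group $G=\pi_1(\Sigma)$ injects into $\pi_1(M)$. Closed curves in $\Sigma$ which are freely homotopic in $M$ are freely homotopic in $S$. No essential closed curve in $\Sigma$ is homotopic into a torus of $\partial M$.

\subsection{Completion of the proof}
Let $N$ be the complement in $M$ of
\begin{equation}\label{link}
\big((\delta\cup c\cup e)\times\{1\}\big)\ \cup\ \big((a\cup b)\times\{2\}\big).
\end{equation}
Give it the geometrically finite structure of Section \ref{appendix}, with bottom conformal boundary $Y$ in case (i). We carry out the three fillings of Section \ref{three}.

During the first two, $\delta$ is left unfilled. Thus the peripheral elements of $G$ stay parabolic, and the representations of $G$ are normalized. Twisting about $e$ preserves $\Sigma$ and $\delta$, so $(*)$ persists. Its consequences show, just as before, that $\theta^*(H_i)$ has no accidental parabolics. Loops in $\Sigma$ do not cross $\delta$, so the equation $\theta=(\sigma|G)_w$ is also unchanged.

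In the third filling we give the coefficient $n$ to $c$ and to every component of $\delta$. The resulting $\rho_n$ are geometrically finite structures on $M$ with no accidental parabolics, and they converge to $\sigma$. Proposition \ref{criterion} applies with $\Pi=\pi_1(M)$.

In case (i) the $\rho_n$ lie in $B_Y$, and we take $\mathcal Z=\overline B_Y$. In case (ii) we take $\mathcal Z=AH(M)$. The $\rho_n$ all lie in the component of its interior determined by the marked oriented manifold $M$. Every other component is determined in the same way by a manifold homotopy equivalent to $M$; see \cite{Ca}. Such a manifold has negative Euler characteristic, so it too has a boundary component of genus at least two, and the argument applies to it. This completes the proof of Theorem \ref{wild}.

\section{Appendix on the link complement}\label{appendix}

We explain why the complement $N$ of the link (\ref{link}) has a geometrically finite structure with no parabolics other than those coming from the link, the tori of $\partial M$ and the punctures of $S$. Links of this kind are familiar from \cite{BO} and \cite{KT}. Write $C_1=\delta\cup c\cup e$ and $C_2=a\cup b$. These curves are non-peripheral and pairwise non-isotopic in $S$.

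Cut $N$ along the surfaces $(S-C_j)\times\{j\}$ for $j=1,2$. The pieces are a copy of $M$ and two copies of $S\times I$. By $(*)$ the cutting surfaces are incompressible in each piece, so $N$ is irreducible.

Put an incompressible torus in minimal position with respect to these surfaces. If it misses them, it is parallel to a torus of $\partial M$. Otherwise it is cut into incompressible annuli. An annulus with both ends on one level is parallel into that level, by $(*)$, and by minimality it passes around exactly one curve of the link. Any other annulus is vertical in $S\times[1,2]$. Thus all the annuli have the same core curve in $S$. If a vertical annulus occurred, this curve would belong to both $C_1$ and $C_2$. So none occurs, and the torus is parallel to the boundary of a neighborhood of one link component. The same cutting argument excludes essential annuli with both ends on the designated cusps.

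The manifold $N$ is not Seifert fibered, since it has a boundary component of negative Euler characteristic. Thurston's hyperbolization theorem for pared manifolds \cite{Mo} now gives the required structure.

\begin{thebibliography}{BBCLM}

\bibitem[AG]{AG} U. Alvarez and R. Geoghegan, {\it Topological posets and tropical phased matroids}, arXiv:2106.09753.

\bibitem[AC]{AC} J. Anderson and R. Canary, {\it Algebraic limits of Kleinian groups which rearrange the pages of a book}, Invent. Math. 126 (1996).

\bibitem[Be]{Be} L. Bers, {\it On boundaries of Teichm\"uller spaces and on Kleinian groups I}, Ann. of Math. 91 (1970).

\bibitem[Bo]{Bo} F. Bonahon, {\it Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986).

\bibitem[BO]{BO} F. Bonahon and J.-P. Otal, {\it Vari\'et\'es hyperboliques \`a g\'eod\'esiques arbitrairement courtes}, Bull. London Math. Soc. 20 (1988).

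\bibitem[Br1]{Br1} J. Brock, {\it Continuity of Thurston's length function}, Geom. Funct. Anal. 10 (2000).

\bibitem[Br2]{Br2} J. Brock, {\it Boundaries of Teichm\"uller spaces and end-invariants for hyperbolic 3-manifolds}, Duke Math. J. 106 (2001).

\bibitem[BBCM]{BBCM} J. Brock, K. Bromberg, R. Canary and Y. Minsky, {\it Local topology in deformation spaces of hyperbolic 3-manifolds}, Geom. Topol. 15 (2011).

\bibitem[BBCLM]{BBCLM} J. Brock, K. Bromberg, R. Canary, C. Lecuire and Y. Minsky, {\it Local topology in deformation spaces of hyperbolic 3-manifolds II}, Groups Geom. Dyn. 13 (2019).

\bibitem[BCM]{BCM} J. Brock, R. Canary and Y. Minsky, {\it The classification of Kleinian surface groups, II: The Ending Lamination Conjecture}, Ann. of Math. 176 (2012).

\bibitem[Bm]{Bm} K. Bromberg, {\it The space of Kleinian punctured torus groups is not locally connected}, Duke Math. J. 156 (2011).

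\bibitem[BH]{BH} K. Bromberg and J. Holt, {\it Self-bumping of deformation spaces of hyperbolic 3-manifolds}, J. Differential Geom. 57 (2001).

\bibitem[Ca]{Ca} R. Canary, {\it Introductory bumponomics: the topology of deformation spaces of hyperbolic 3-manifolds}, in Teichm\"uller Theory and Moduli Problem, Ramanujan Math. Soc., 2010.

\bibitem[Co]{Co} T. Comar, {\it Hyperbolic Dehn surgery and convergence of Kleinian groups}, Ph.D. thesis, University of Michigan, 1996.

\bibitem[FPS]{FPS} D. Futer, J. Purcell and S. Schleimer, {\it Effective drilling and filling of tame hyperbolic 3-manifolds}, Comment. Math. Helv. 97 (2022).

\bibitem[HM]{HM} J. Hubbard and H. Masur, {\it Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem[J]{J} T. J\o rgensen, {\it On discrete groups of M\"obius transformations}, Amer. J. Math. 98 (1976).

\bibitem[KT]{KT} S. Kerckhoff and W. Thurston, {\it Non-continuity of the action of the modular group at Bers' boundary of Teichm\"uller space}, Invent. Math. 100 (1990).

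\bibitem[Le]{Le} C. Lecuire, {\it An extension of the Masur domain}, in Spaces of Kleinian Groups, London Math. Soc. Lecture Note Ser. 329, 2006.

\bibitem[Ma]{Ma} A. Magid, {\it Deformation spaces of Kleinian surface groups are not locally connected}, Geom. Topol. 16 (2012).

\bibitem[McC]{McC} M. McCord, {\it Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966).

\bibitem[McM]{McM} C. McMullen, {\it Complex earthquakes and Teichm\"uller theory}, J. Amer. Math. Soc. 11 (1998).

\bibitem[Mi]{Mi} Y. Minsky, {\it The classification of punctured-torus groups}, Ann. of Math. 149 (1999).

\bibitem[Mo]{Mo} J. Morgan, {\it On Thurston's uniformization theorem for three-dimensional manifolds}, in The Smith Conjecture, Academic Press, 1984.

\bibitem[Oh1]{Oh1} K. Ohshika, {\it Ending laminations and boundaries for deformation spaces of Kleinian groups}, J. London Math. Soc. 42 (1990).

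\bibitem[Oh2]{Oh2} K. Ohshika, {\it Reduced Bers boundaries of Teichm\"uller spaces}, Ann. Inst. Fourier 64 (2014).

\bibitem[Sh]{Sh} R. Sher, {\it Realizing cell-like maps in Euclidean space}, General Topology Appl. 2 (1972).

\bibitem[SS]{SS} P. Susskind and G. Swarup, {\it Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math. 114 (1992).

\bibitem[Th]{Th} W. Thurston, {\it Hyperbolic structures on 3-manifolds I: Deformation of acylindrical manifolds}, Ann. of Math. 124 (1986).

\end{thebibliography}

\end{document}
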